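\documentclass[leqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\bA{\mathbb{A}}
\newcommand\bC{\mathbb{C}}
\newcommand\bG{\mathbb{G}}
\newcommand\bP{\mathbb{P}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\cF{\mathcal{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\dd{\mathrm{d}}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Spec{Spec}
\newcommand\case[1]{\textup{(}\textit{#1}\textup{)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Mordell--Lang and the canonical volume]{A Mordell--Lang bound linear in the canonical volume for abelian varieties without constant part}
\author{Claude}
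\date{Autonomous unpublished manuscript}
\keywords{Abelian varieties, Torsion points, Mordell--Lang conjecture, Manin map}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety without constant part over a differential field of characteristic zero, $\Gamma$ a subgroup of finite rank, and $X$ a smooth subvariety of general type and dimension $n$. We show that $X\cap\Gamma$ is covered by at most $cK_X^n$ cosets contained in $X$. The constant $c$ is explicit and depends only on $n$, the rank of $\Gamma$ and the order of the Manin map of $A$. In particular no polarization intervenes, and $c$ is independent of $\dim A$ when the Kodaira--Spencer map is bijective. The linear growth in $K_X^n$ is best possible in every dimension. The result extends to arbitrarily singular curves and surfaces, and to varieties that merely map to $A$.
\end{abstract}

\maketitle

\section{Introduction}

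Let $K$ be an algebraically closed field of characteristic zero and let $A$ be an abelian variety over $K$ of dimension $g\geq 1$. Fix a subgroup $\Gamma$ of $A(K)$ of finite rank $r=\dim_\bQ\Gamma\otimes\bQ$; the torsion subgroup is an example with $r=0$. Varieties are irreducible and subvarieties are closed. By a \emph{coset} we mean a translate of an abelian subvariety, possibly a point. The following uniform version of the Mordell--Lang conjecture is due to Gao, Ge and K\"uhne \cite{GGK}.

\begin{theorem}\label{theo:GGK}
Let $X$ be a subvariety of $A$, of degree $\delta$ with respect to an ample line bundle. Then $X\cap\Gamma$ is covered by at most $c(g,\delta)^{1+r}$ cosets contained in $X$.
\end{theorem}

The constant is not made explicit in \cite{GGK}, where the question of explicit bounds is raised. One can further ask for the true order of magnitude, and for a bound in terms of $X$ itself, as in the case of a curve in its jacobian, where the parameter is the genus. The natural analogue of the genus for a variety $X$ of general type and dimension $n$ is its canonical volume $\vol(X)$. This is a birational invariant, equal to $K_X^n$ when $X$ is smooth with $K_X$ nef, and to $2\gamma-2$ for a curve of geometric genus $\gamma$.

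We answer these questions for smooth subvarieties, and for all curves and surfaces, when $A$ has no constant part. Let $\partial$ be a derivation of $K$, with field of constants $k$. We say that $A$ is \emph{without constant part} if no non-zero abelian subvariety of $A$ can be defined over $k$. The usual example is an abelian variety of trace zero over the algebraic closure of the function field of a curve. Since $\bC$ has a derivation with field of constants $\overline{\bQ}$ (see \cite{HP00}), our results also apply to every complex abelian variety having no non-zero abelian subvariety definable over $\overline{\bQ}$.

We denote by $\ell$ the order of the Manin map of $A$ as a differential operator. Its definition is recalled in \S~\ref{sec:manin}. We always have $\ell\leq g+1$. Whatever the value of $g$, we have $\ell\leq 2$ if the Kodaira--Spencer map $H^0(A,\Omega^1_A)\to H^1(A,\cO_A)$ is bijective, or if $A$ is isogenous to a product of elliptic curves. Given $n\geq1$, we put
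\begin{equation*}
N=(\ell+1)n+r.
\end{equation*}

\begin{theorem}\label{theo:intromain}
Suppose that $A$ is without constant part, and let $X$ be a subvariety of $A$ of general type and dimension $n\geq1$. Suppose either that $X$ is smooth or that $n\leq 2$. Then $X\cap\Gamma$ is covered by at most
\begin{equation*}
2^{6N^2}\vol(X)
\end{equation*}
cosets contained in $X$.
\end{theorem}

The exponent $1$ of $\vol(X)$ cannot be lowered for any $n$, even for torsion points on a fixed abelian variety (Proposition~\ref{prop:sharp}). If $X$ is smooth, then $K_X^n\leq\delta^{n+1}$, where $\delta$ is its degree in any projective embedding (by the double point formula). So the Theorem also gives an explicit bound in terms of the degree.

It is not necessary for $X$ to be embedded in $A$. Theorem~\ref{theo:intromain} will be deduced from the next result, in which the bound does not depend on the morphism $f$. We write $\deg_\Theta Z=\Theta^{\dim Z}\cdot Z$.

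\begin{theorem}\label{theo:main}
Suppose that $A$ is without constant part. Let $V$ be a normal projective variety of dimension $n\geq1$ with $K_V$ Cartier, and let $H$ be a very ample divisor such that $\Theta=K_V+(n+2)H$ is ample. Let $f:V\to A$ be any morphism. Then there are subvarieties $Z_1,\dots,Z_s$ of $V$ such that each $f(Z_i)$ is a coset, every smooth point of $V$ in $f^{-1}(\Gamma)$ lies on some $Z_i$, and
\begin{equation*}
\sum_{i=1}^s\deg_\Theta Z_i\leq 2^{5N^2}\,\Theta^n.
\end{equation*}
\end{theorem}

Taking for $V$ a power of a curve of genus $\gamma$, we obtain for example a bound $O(\gamma^n)$ for the number of cosets needed to cover the torsion points of the subvariety $W_n$ of its jacobian, provided the Kodaira--Spencer map is bijective. This too is of the right order (see subsection~\ref{sub:jac}).

The general strategy of the proof is that of Buium \cite{Bu92}, \cite{Bu93} and of Hrushovski and Pillay \cite{HP00}. Using the Manin map \cite{Ma63}, one enlarges $\Gamma$ to the set of solutions of a system of differential equations, and then counts solutions. The qualitative finiteness statement that we need is due to Buium (Theorem~\ref{theo:buium}). We write the system on $V$ instead of on $A$. It then has only $N$ unknowns, and we show in \S~\ref{sec:poles} that the poles of its coefficients are bounded by $2\ell\Theta$, whatever $A$ and $f$ may be.

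It remains to count the solutions with a bound linear in $\Theta^n$. Binyamini \cite{Bi17} has proved B\'ezout theorems for differential equations in an affine space. His constants depend on the dimension of the space, while projecting $V$ to a space of bounded dimension increases the degrees of the equations. We therefore prove in \S~\ref{sec:count} a B\'ezout theorem on a polarized variety. The idea of replacing a singular intersection by a limit of generically smooth complete intersections is taken from \cite{Bi17}; similar deformations appear in Gabrielov's work on multiplicities \cite{Ga99}.

For a non-isotrivial curve of genus $\gamma$ in its jacobian, Looper, Silberman and Wilms \cite{LSW} bound the number of torsion points by $16\gamma^2+32\gamma+124$. Their bound is quadratic in the volume, but it holds in every characteristic and does not involve $\ell$. In higher dimension, the explicit bounds of R\'emond \cite{Re00} and of Galateau and Mart\'{\i}nez \cite{GM} involve the degree, the dimension of $A$ and arithmetic invariants of $A$. Those of David and Philippon \cite{DP07} concern powers of an elliptic curve, and those of \cite{HP00} and \cite{Bi17} concern transcendental points on constant varieties.

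Our method does not apply to abelian varieties defined over $\overline{\bQ}$, and its dependence on $r$ is weaker than that of Theorem~\ref{theo:GGK}. We do not know whether $\ell$ can be removed from the constant in general, or whether Theorem~\ref{theo:intromain} holds for singular $X$ of dimension at least three.

\section{The order of the Manin map}\label{sec:manin}

The constructions of this section go back to \cite{Ma63} and \cite{Bu92}. We give details because we need to control orders and weights.

Let $Y$ be a smooth variety over $K$ and let $j\geq0$. The jet space $J^jY$ is the variety whose points in a $K$-algebra $B$ are the points of $Y$ in $B[\tau]/(\tau^{j+1})$, this ring being a $K$-algebra by $a\mapsto\sum_i\partial^i(a)\tau^i/i!$. Every $P\in Y(K)$ has a jet $\nabla_jP\in J^jY(K)$. If $y_1,\dots,y_m$ are \'etale coordinates on an open subset $U$ of $Y$, then $J^jU=U\times\bA^{mj}$, with fibre coordinates $y_a^{(i)}$ ($1\leq i\leq j$) taking the value $\partial^i(y_a(P))$ at $\nabla_jP$. The total derivative is
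\begin{equation}\label{eq:total}
D=\partial_0+\sum_a y_a^{(1)}\frac{\partial}{\partial y_a}+\sum_a\sum_{i\geq1}y_a^{(i+1)}\frac{\partial}{\partial y_a^{(i)}},
\end{equation}
where $\partial_0$ extends $\partial$ and kills all the coordinates.

We give $y_a^{(i)}$ the weight $i$ and functions on $U$ the weight $0$. Since $D$ raises weights by at most one, the property of having weight at most $w$ is independent of the coordinates, and is preserved under pull-back by morphisms of smooth varieties.

The variety $J^jA$ is a commutative algebraic group and $\nabla_j$ is a homomorphism. Let $G_j$ be the kernel of $J^jA\to A$. The formal logarithm of $A$ identifies $G_j$ with the vector group $\big(\tau K[\tau]/(\tau^{j+1})\big)^g$. The coefficient of $\tau^i$ in a component of the logarithm has weight at most $i$. Hence every linear form on $G_j$ has weight at most $j$.

A \emph{Manin map of order $j$}, where $j\geq1$, is a homomorphism $\mu:J^jA\to\bG_a^g$ whose restriction to the kernel of $J^jA\to J^{j-1}A$ is an isomorphism. We define $\ell$ to be the least $j$ for which one exists.

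\begin{lemma}\label{lem:order}
\case{i} We have $\ell\leq g+1$. More precisely, $\ell\leq g_0+1$, where $g_0$ is the largest dimension of a simple factor of $A$.

\case{ii} If the Kodaira--Spencer map is bijective, then $\ell\leq2$.

\case{iii} The components of a Manin map of order $j$ have weight at most $j$.
\end{lemma}

\begin{proof}
A linear form on $G_j$ defines by push-out an extension of $A$ by $\bG_a$, and it extends to a homomorphism $J^jA\to\bG_a$ if and only if this extension splits. The group of such extensions is $H^1(A,\cO_A)$ (see \cite{Se59}, Chapter VII). Let $I_j\subseteq H^1(A,\cO_A)$ be the subspace of classes obtained in this way, so that $0=I_0\subseteq I_1\subseteq\cdots$.

Suppose $I_j=I_{j-1}$. Given a linear form on the kernel of $G_j\to G_{j-1}$, extend it to $G_j$ and subtract a linear form on $G_{j-1}$ with the same class. The result extends to $J^jA$. Applying this to a basis of linear forms gives a Manin map of order $j$.

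\case{i} Since $\dim H^1(A,\cO_A)=g$, we have $I_j=I_{j-1}$ for some $j\leq g+1$. For the second assertion, note that the total derivative of a Manin map of order $j$ is one of order $j+1$, that a product of Manin maps of order $j$ is a Manin map, and that so is the pull-back of a Manin map by an isogeny.

\case{ii} The torsor $J^1A\to A$ is the torsor of liftings of $\partial$, whose class is the Kodaira--Spencer class. Thus $I_1$ is the image of the Kodaira--Spencer map, and the hypothesis gives $I_2=I_1$.

\case{iii} It suffices to check this on the fibre above each $P\in A(K)$. Translation by $P$ is an automorphism of the variety $A$, so it preserves the filtration by weight. It induces translation by $\nabla_jP$ on $J^jA$, which identifies $G_j$ with the fibre above $P$. Under this identification, each component of the Manin map becomes the sum of an element of $K$ and a linear form on $G_j$.
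\end{proof}

Fix a Manin map $\mu=(\mu_1,\dots,\mu_g)$ of order $\ell$, and write $\mu(P)$ for $\mu(\nabla_\ell P)$. Choose $Q_1,\dots,Q_r\in\Gamma$ forming a basis of $\Gamma\otimes\bQ$, and put
\begin{equation*}
\Gamma^\sharp=\big\{P\in A(K)\mid \mu(P)\in k\,\mu(Q_1)+\cdots+k\,\mu(Q_r)\big\}.
\end{equation*}
This is a Kolchin closed subgroup containing $\Gamma$. The projection and $\mu$ define an isomorphism $J^\ell A\to J^{\ell-1}A\times\bG_a^g$. Therefore a point of $\Gamma^\sharp$ with values in a differential extension of $K$ generates a differential field of transcendence degree at most $\ell g+r$ over $K$. In other words, $\Gamma^\sharp$ is finite dimensional.

We shall use the following theorem of Buium \cite{Bu92}; see also \cite{Hr96} and \cite{Pi04}.

\begin{theorem}\label{theo:buium}
Suppose that $K$ is differentially closed and that $A$ is without constant part. Let $\Sigma$ be a finite dimensional Kolchin closed subgroup of $A(K)$, and let $Y$ be a subvariety of $A$ in which $Y\cap\Sigma$ is Zariski dense. Then $Y$ is a coset.
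\end{theorem}

\section{Bounds on poles along the ramification divisor}\label{sec:poles}

Let $V$, $H$ and $f$ be as in Theorem~\ref{theo:main}. Choose sections $h_0,\dots,h_n$ of $\cO_V(H)$ without common zero. They define a finite morphism $\pi:V\to\bP^n$. Let $R$ be its ramification divisor. Since $R\sim K_V+(n+1)H$, we can and do take
\begin{equation*}
\Theta=\operatorname{div}(h_0)+R.
\end{equation*}
Let $U$ be the complement of the support of $\Theta$. By purity of the branch locus, $U$ is smooth and the functions $x_a=h_a/h_0$ are \'etale coordinates on it. As $H$ is very ample, the sections can be chosen so that $U$ contains any given finite set of smooth points.

Write $\partial_a=\partial/\partial x_a$ for $1\leq a\leq n$, and let $\partial_0$ be the derivation of $K(V)$ that extends $\partial$ and kills $x_1,\dots,x_n$. We view $H^0(V,m\Theta)$ as a space of functions on $U$.

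\begin{lemma}\label{lem:poles}
\case{i} For $0\leq a\leq n$ and $m\geq0$, we have
\begin{equation*}
\partial_aH^0(V,m\Theta)\subseteq H^0(V,(m+2)\Theta).
\end{equation*}

\case{ii} The pull-back $f^*\mu_i$ to $J^\ell U$ is a polynomial of degree at most $\ell$ in the $x_a^{(j)}$, with coefficients in $H^0(V,2\ell\Theta)$.
\end{lemma}

\begin{proof}
The $\partial_a$ preserve $\cO(U)$, so only the components $E$ of $\Theta$ need be considered. Let $e$ be the ramification index of $\pi$ along $E$. The multiplicity of $E$ in $\Theta$ is at least $\max(1,e-1)\geq e/2$.

Each $\partial_a$ preserves all the local rings of $\bP^n$. Let $\cO'$ be the strict henselization of the local ring of $\pi(E)$, and $\varpi$ a uniformizer of it. Then $\partial_a$ preserves $\cO'$, and the strict henselization of $\cO_{V,E}$ is $\cO'[y]$ with $y^e=\varpi$. From $\partial_ay=\partial_a\varpi/(ey^{e-1})$ we deduce that
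\begin{equation}\label{eq:ord}
\ord_E(\partial_a\varphi)\geq\ord_E(\varphi)-e\qquad\text{for all }\varphi\in K(V).
\end{equation}
This proves \case{i}.

Since $V$ is normal, it is smooth at the generic point of $E$. Choose \'etale coordinates $y_1,\dots,y_n$ there. By Lemma~\ref{lem:order}~\case{iii}, $f^*\mu_i$ is a polynomial of weight at most $\ell$ in the $y_a^{(j)}$ with coefficients in $\cO_{V,E}$. By (\ref{eq:total}) and (\ref{eq:ord}), $y_a^{(j)}=D^jy_a$ is a polynomial of weight at most $j$ in the $x_b^{(j')}$, whose coefficients have order at least $-je$ along $E$. So the coefficients of $f^*\mu_i$ have order at least $-\ell e$, which proves \case{ii}.
\end{proof}

\section{Bounds on degrees of sets of solutions}\label{sec:count}

In this section $K$ is differentially closed and $N$ is any positive integer. Let $\overline{M}$ be a normal projective variety of dimension $N$, let $\Lambda$ be an effective ample Cartier divisor on it, and let $M$ be the complement of its support. Put $L_m=H^0(\overline{M},m\Lambda)\subseteq\cO(M)$. The \emph{total degree} of a closed subset of $M$ is the sum of the $\Lambda$-degrees of the closures in $\overline M$ of its irreducible components.

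We suppose given \'etale coordinates $z_1,\dots,z_N$ on $M$. Write $\partial_i=\partial/\partial z_i$, and let $\partial_0$ extend $\partial$ and kill the $z_i$. We assume that
\begin{equation}\label{eq:hyp}
\partial_iL_m\subseteq L_{m+2}\qquad(0\leq i\leq N,\ m\geq0).
\end{equation}

We use exterior forms in $N+1$ symbols $\dd z_0,\dots,\dd z_N$, and put $\dd s=\sum_{i=0}^N\partial_i(s)\,\dd z_i$. Let $x:\cO(M)\to B$ be a homomorphism of $K$-algebras, and let $\Delta$ be a derivation of $B$ whose restriction to $K$ is $\lambda\partial$, with $\lambda\in B$. Then
\begin{equation}\label{eq:chain}
\Delta(s(x))=\dd s(x)\big(\lambda,\Delta z_1(x),\dots,\Delta z_N(x)\big)\qquad\text{for all }s\in\cO(M).
\end{equation}
Indeed, the two sides are derivations in $s$ that agree on $K[z_1,\dots,z_N]$.

Let $\cF$ be a subspace of $L_{2N}$, and let $\theta_1,\dots,\theta_q$, with $q<N$, be $1$-forms with coefficients in $L_{2N}$. A point $P\in M(K)$ is a \emph{solution} if all elements of $\cF$ vanish at $P$ and
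\begin{equation*}
\theta_a(P)\big(1,\partial z_1(P),\dots,\partial z_N(P)\big)=0\qquad(1\leq a\leq q).
\end{equation*}
Let $\cS$ be the set of solutions.

\begin{prop}\label{prop:bezout}
The Zariski closure of $\cS$ has total degree at most $2^{3N^2+2N+1}\Lambda^N$.
\end{prop}

We introduce a variable $t$ with $\partial_it=0$ for all $i$. Put
\begin{equation*}
d_j=2^{j-1}(2N^2+2)-2,\quad\text{so that}\quad d_{j+1}=2N^2+\sum_{i=1}^j(d_i+2).
\end{equation*}
A \emph{family of codimension $j$} is given by $s_1,\dots,s_j$ with $s_i\in L_{d_i}[t]$. We attach to it the union $\cX$ of those irreducible components of $\{s_1=\cdots=s_j=0\}\subseteq M\times\bA^1$ on which the matrix $(\partial_is_a)_{1\leq i\leq N,\,1\leq a\leq j}$ has generic rank $j$. These components have dimension $N+1-j$ and dominate $\bA^1$. Hence the set-theoretic fibre $\cX_0\subseteq M$ above $t=0$ is empty or of pure dimension $N-j$.

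By B\'ezout's inequality the generic fibre of $\cX$ has total degree at most $d_1\cdots d_j\Lambda^N$. The closure of $\cX$ in $\overline{M}\times\bA^1$ is flat over $\bA^1$. Therefore
\begin{equation}\label{eq:degfamily}
\text{the total degree of $\cX_0$ is at most }d_1\cdots d_j\Lambda^N.
\end{equation}
We call a component $W$ of $\cX_0$ \emph{final} if $\cS\cap W$ is Zariski dense in $W$. The main step is the following Lemma.

\begin{lemma}\label{lem:step}
Let $\cX$ be a family of codimension $j<N$, and let $S$ be a finite subset of $\cS\cap\cX_0$ meeting no final component. Then there are at most $2^{N+1}$ families of codimension $j+1$ whose fibres above $0$ cover $S$.
\end{lemma}

\begin{proof}
We attach two arcs to each point of $S$, find in a short list a function with different valuations along them, and cut by a level set of that function.

\case{a} \emph{The two arcs.} Let $P\in S$. Let $\cY$ be the normalization of a component of $\cX$ containing $(P,0)$, and let $p\in\cY$ lie above $(P,0)$. Choose a component $W'$ of the divisor $t=0$ of $\cY$ passing through $p$. Its image $W$ is a component of $\cX_0$ containing $P$, so $W$ is not final.

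Choose a curve in $\cY$ through $p$ on which $t\neq0$ and the above matrix has rank $j$ generically. A branch of this curve at $p$ gives an arc
\begin{equation*}
\xi:\Spec K[[t^{1/m}]]\to\cY
\end{equation*}
with centre $p$, for some $m\geq1$. Next, let $F$ be an algebraic closure of $K(W')$. The completed local ring of $\cY$ along $W'$ is a discrete valuation ring with a coefficient field containing $K$. So it embeds over $K[t]$ in some $F[[t^{1/m'}]]$. This gives an arc
\begin{equation*}
\eta:\Spec F[[t^{1/m'}]]\to\cY
\end{equation*}
whose centre is the generic point of $W'$ and whose generic point maps to that of $\cY$. Write $v_\xi$ and $v_\eta$ for the orders in $t$ along the two arcs. Both are non-negative on $\cO_{\cY,p}$. The order of a form is the least order of its coefficients.

Put $\sigma=\dd s_1\wedge\cdots\wedge\dd s_j$, with $\sigma=1$ if $j=0$. It is non-zero along both arcs. Let $\sigma_\xi$ and $\sigma_\eta$ be its leading coefficients, which are non-zero $j$-forms on $K^{N+1}$ and $F^{N+1}$ respectively.

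Let $\partial$ act coefficientwise on $K[[t^{1/m}]]$. Since the $s_a$ vanish along $\xi$, formula (\ref{eq:chain}) shows that the contraction of $\sigma(\xi)$ with $(1,\partial z_1(\xi),\dots,\partial z_N(\xi))$ is zero. Taking leading coefficients, we find
\begin{equation}\label{eq:contract}
\iota_w\sigma_\xi=0,\qquad\text{where }w=\big(1,\partial z_1(P),\dots,\partial z_N(P)\big).
\end{equation}

Now let $T\subseteq F^{N+1}$ be the space of vectors $(\lambda,\Delta z_1,\dots,\Delta z_N)$, where $\Delta$ runs over the derivations of $F$ whose restriction to $K$ is of the form $\lambda\partial$, and the $z_i$ are restricted to $W$. The field $F$ is algebraic over $K(z_1,\dots,z_N)$ and has transcendence degree $N-j$ over $K$. Hence $\dim T=N+1-j$. Letting $\Delta$ act coefficientwise on $F[[t^{1/m'}]]$, we see as before that the contraction of $\sigma_\eta$ with every vector of $T$ is zero. So $\sigma_\eta$ generates the line $\bigwedge^jT^\perp$. It follows that, for every form $\alpha$ on $F^{N+1}$,
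\begin{equation}\label{eq:restrict}
\sigma_\eta\wedge\alpha\neq0\quad\text{if and only if}\quad\alpha|_T\neq0.
\end{equation}

\case{b} \emph{The list of functions.} For $I\subseteq\{1,\dots,q\}$, let $\theta_I$ be the exterior product of the $\theta_a$ with $a\in I$. For each form $\alpha$ equal to some $\theta_I$ or some $\dd z_0\wedge\theta_I$, let $a_\alpha$ be a general $K$-linear combination of the coefficients of $\sigma\wedge\alpha$. Let $b_0$ be a general $K$-linear combination of the coefficients of $\sigma$, and let $a_0$ be a general element of $\cF$. As $S$ is finite, these can be chosen independently of $P$ so that
\begin{equation*}
v(a_\alpha)=v(\sigma\wedge\alpha),\qquad v(b_0)=v(\sigma),\qquad v(a_0)=\min_{s\in\cF}v(s)
\end{equation*}
along all the arcs chosen in \case{a}. Our list consists of the fractions $a_0/1$ and $a_\alpha/b_0$. It has at most $2^{q+1}+1\leq2^{N+1}$ members. By (\ref{eq:hyp}), their numerators and denominators lie in $L_{d_{j+1}}[t]$.

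We claim that for each $P\in S$ there is a fraction $u$ in the list such that
\begin{equation}\label{eq:differ}
\text{one of $v_\xi(u)$, $v_\eta(u)$ is zero and the other is positive (possibly infinite).}
\end{equation}
If $\cF$ does not vanish on $W$, take $u=a_0$. Suppose then that $\cF$ vanishes on $W$. If $T$ contained a vector with $\lambda=1$ annihilated by all the $\theta_a$, then the generic point of $W$ would be a solution in the differential extension $(F,\Delta)$ of $K$. Since $K$ is differentially closed, every non-empty open subset of $W$ would contain a solution, and $W$ would be final. Therefore $\dd z_0|_T$ is a linear combination of the $\theta_a|_T$.

Choose $I$ so that the $\theta_a|_T$ with $a\in I$ form a basis of the span of all the $\theta_a|_T$. By (\ref{eq:restrict}), at the generic point of $W$ we have
\begin{equation*}
\sigma_\eta\wedge\theta_I\neq0,\qquad\sigma_\eta\wedge\dd z_0\wedge\theta_I=0.
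\end{equation*}
On the other hand, $P$ is a solution, so $\theta_a(P)(w)=0$ for all $a$. Together with (\ref{eq:contract}), this gives
\begin{equation*}
\iota_w\big(\sigma_\xi\wedge\dd z_0\wedge\theta_I(P)\big)=\pm\,\sigma_\xi\wedge\theta_I(P).
\end{equation*}
Thus $\sigma_\xi\wedge\theta_I(P)$ and $\sigma_\xi\wedge\dd z_0\wedge\theta_I(P)$ are both zero or both non-zero. In the first case take $\alpha=\theta_I$, and in the second $\alpha=\dd z_0\wedge\theta_I$. Then $u=a_\alpha/b_0$ satisfies (\ref{eq:differ}).

\case{c} \emph{The new families.} Choose an integer $e\geq1$ such that every positive value occurring in (\ref{eq:differ}), as $P$ runs over $S$, exceeds $1/e$. For $c\in K^\times$ and each fraction $u=a/b$ in the list, consider the family of codimension $j+1$ given by
\begin{equation}\label{eq:new}
s_1(t^e),\ \dots,\ s_j(t^e),\ \ a(t^e)-c\,t\,b(t^e).
\end{equation}
Fix $P\in S$ and a fraction $u$ satisfying (\ref{eq:differ}). To finish, it suffices to show that $P$ lies in the fibre above $0$ of this family for all but finitely many $c$.

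The function $\varphi=u^e/t$ on $\cY$ has order $-1$ along one arc and positive order along the other. So neither $\varphi$ nor $\varphi^{-1}$ belongs to $\cO_{\cY,p}$. This has two consequences.

First, $u$ is transcendental over $K(t)$. Otherwise the normal local ring $\cO_{\cY,p}$ would contain the integral closure of $K[t]$ in $K(t,u)$, and therefore a valuation ring of $K(t,u)$, which contains $\varphi$ or $\varphi^{-1}$. Since the characteristic is zero, the matrix of partial derivatives of $s_1,\dots,s_j,u$ with respect to $z_1,\dots,z_N$ thus has rank $j+1$ on a dense open subset $\cY^\circ$ of $\cY$. We may suppose that $t$ and $b$ do not vanish on $\cY^\circ$.

Second, let $G\subseteq\cY\times\bP^1$ be the closure of the graph of $\varphi$. By Zariski's main theorem, the fibre of $G$ above $p$ is not finite, so $G$ contains $\{p\}\times\bP^1$.

The fibres of $G\to\bP^1$ have pure dimension $N-j$. For all but finitely many $c$, every component of the fibre above $c^e$ meets the inverse image of $\cY^\circ$. Take a component passing through $(p,c^e)$, and let $Y$ be its image in $M\times\bA^1$. Then $Y$ is a subvariety of dimension $N-j$ containing $(P,0)$, on which $u^e=c^et$. Let $Y'$ be the closure of its image under the rational map $(x,t)\mapsto(x,u(x,t)/c)$. The finite morphism $(x,t)\mapsto(x,t^e)$ maps $Y'$ onto $Y$. Hence $Y'$ has dimension $N-j$ and contains $(P,0)$.

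The functions (\ref{eq:new}) vanish on $Y'$. At its generic point the partial derivatives of the last one are $b\,\partial_iu$, so their matrix of partial derivatives has rank $j+1$. Therefore $Y'$ is one of the components of the new family, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bezout}]
Put $B=2^{3N^2+2N+1}\Lambda^N$. Let $S$ be a finite subset of $\cS$. Start from the family $M\times\bA^1$ of codimension $0$ and apply Lemma~\ref{lem:step} repeatedly, setting aside at each stage the points that lie on a final component. In codimension $N$, a remaining point of $S$ is itself a final component. We use at most $2^{(N+1)j}$ families of codimension $j$, and $d_i\leq2^{2N+1}$ for $i\leq N$. By (\ref{eq:degfamily}), $S$ is contained in a union $Z(S)$ of final components, of total degree at most
\begin{equation*}
\sum_{j=0}^N2^{(3N+2)j}\Lambda^N\leq B.
\end{equation*}
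By definition, $Z(S)$ is contained in the closure of $\cS$.

Embed $\overline{M}$ in projective space by a multiple $m\Lambda$. Every closed subset of $M$ of total degree at most $B$ is then cut out by forms of degree $m^NB$. These forms make up a finite dimensional space, so we can choose $S$ such that those vanishing on $S$ vanish on $\cS$. For this choice $Z(S)$ contains $\cS$, and so is equal to its closure.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}

Suppose first that $K$ is differentially closed. Let $Z_1,\dots,Z_s$ be the irreducible components of the Zariski closure of the set of smooth points of $V$ lying in $f^{-1}(\Gamma^\sharp)$. They cover the smooth points in $f^{-1}(\Gamma)$. Since $\Gamma^\sharp\cap f(Z_i)$ is dense in $f(Z_i)$, Theorem~\ref{theo:buium} shows that $f(Z_i)$ is a coset. It remains to bound the degrees.

Choose $\pi$ in \S~\ref{sec:poles} so that $U$ meets every $Z_i$. Put
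\begin{equation*}
\overline{M}=V\times\bP^{N-n},\qquad\Lambda=\Theta+h,
\end{equation*}
where $h$ is the hyperplane at infinity and pull-backs are understood. Then
\begin{equation*}
M=U\times\bA^{n\ell+r}=J^\ell U\times\bA^r.
\end{equation*}
As coordinates we take the $x_a^{(j)}$ for $0\leq j\leq\ell$, where $x_a^{(0)}=x_a$, and coordinates $c_1,\dots,c_r$ on $\bA^r$. The space $L_m$ consists of the polynomials of degree at most $m$ on $\bA^{n\ell+r}$ with coefficients in $H^0(V,m\Theta)$. So (\ref{eq:hyp}) follows from Lemma~\ref{lem:poles}~\case{i}.

Let $\cF$ be spanned by the functions
\begin{equation*}
f^*\mu_i-\sum_{b=1}^rc_b\,\mu_i(Q_b)\qquad(1\leq i\leq g).
\end{equation*}
By Lemma~\ref{lem:poles}~\case{ii}, $\cF\subseteq L_{2\ell}\subseteq L_{2N}$. This is the only place where $g$ appears, and Proposition~\ref{prop:bezout} is insensitive to the dimension of $\cF$. As $1$-forms we take
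\begin{equation*}
\dd x_a^{(j)}-x_a^{(j+1)}\,\dd z_0\quad(1\leq a\leq n,\ 0\leq j<\ell),\qquad\dd c_b\quad(1\leq b\leq r).
\end{equation*}
There are $N-n$ of them. The solutions are the points $(\nabla_\ell P,c)$ with $P\in U(K)$, $c\in k^r$ and $\mu(f(P))=\sum_bc_b\,\mu(Q_b)$. Thus $\cS$ projects onto $U\cap f^{-1}(\Gamma^\sharp)$.

It follows that each $Z_i$ is the image of a component $\tilde Z_i$ of the closure of $\cS$ in $\overline{M}$. Put $m=\dim Z_i$ and $\tilde m=\dim\tilde Z_i$. Since $\Theta$ and $h$ are nef,
\begin{equation*}
\deg_\Lambda\tilde Z_i\geq\Theta^m\,h^{\tilde m-m}\cdot\tilde Z_i\geq\deg_\Theta Z_i.
\end{equation*}
Also $\Lambda^N=\binom{N}{n}\Theta^n\leq2^N\Theta^n$. As $N\geq2$, Proposition~\ref{prop:bezout} gives
\begin{equation*}
\sum_i\deg_\Theta Z_i\leq2^{3N^2+3N+1}\Theta^n\leq2^{5N^2}\Theta^n.
\end{equation*}

In general, let $\hat K$ be a differential closure of $K$. Its field of constants is again $k$. Since $K$ is algebraically closed, $A$ remains without constant part over $\hat K$, and $\mu$ remains a Manin map. We therefore obtain subvarieties $Z_i$ over $\hat K$. Spread them out over a $K$-variety and specialize at a general $K$-point. The specialization of $Z_i$ is irreducible of the same degree, its image is a coset, and it contains every point of $V(K)$ lying on $Z_i$. This completes the proof. \qed

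\section{Applications and examples}

Throughout this section $A$ is without constant part.

\subsection{Varieties with ample canonical bundle}

\begin{cor}\label{cor:canonical}
Let $V$ be smooth and projective of dimension $n\geq 1$, with $K_V$ ample and globally generated, and let $f:V\to A$ be a morphism. Then $f(V)\cap\Gamma$ is covered by at most $2^{6N^2}K_V^n$ cosets contained in $f(V)$.
\end{cor}

\begin{proof}
If $B$ is ample and globally generated, then $K_V+(n+2)B$ is very ample (\cite{La04}, Example~1.8.23). So we can apply Theorem~\ref{theo:main} with $H=(n+3)K_V$ and $\Theta=(n^2+5n+7)K_V$. Each $Z_i$ has degree at least one. Since $N\geq2n$, we have
\begin{equation*}
(n^2+5n+7)^n\leq(n+3)^{2n}\leq2^{2n(n+1)}\leq2^{N^2},
\end{equation*}
and the result follows.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:intromain}}
Suppose that $X$ is smooth. Then $\Omega^1_X$ is a quotient of a trivial bundle, so $K_X$ is globally generated. It is big by hypothesis. The exceptional locus of the morphism to the canonical model is covered by rational curves \cite{Ka91}, and $A$ contains none, so $K_X$ is ample. Thus Corollary~\ref{cor:canonical} applies with $V=X$. If $n=1$, it applies to the normalization of $X$.

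Suppose that $n=2$. Let $Y$ be the minimal model of $X$ and $V$ its canonical model, so that $\vol(X)=K_Y^2=K_V^2$. The rational map from $Y$ to $A$ is a morphism. It contracts the rational curves, so it factors through a morphism $f:V\to A$ with image $X$. The surface $V$ is normal, $K_V$ is Cartier, and $H=5K_V$ is very ample \cite{Bo73}. Theorem~\ref{theo:main} applies with $\Theta=21K_V$ and gives at most $441\cdot2^{5N^2}K_Y^2$ cosets.

To these we add the images of the singular points of $V$, whose number is less than $b_2(Y)$. Noether's formula and Noether's inequality $2p_g\leq K_Y^2+4$ give
\begin{equation*}
b_2(Y)\leq10+12p_g-K_Y^2\leq5K_Y^2+34\leq39K_Y^2.
\end{equation*}
Since $N\geq4$, the total is at most $2^{6N^2}K_Y^2$. \qed

\subsection{The order of growth is optimal}

\begin{prop}\label{prop:sharp}
Suppose that $A$ is simple and $1\leq n<g$. Then there is a constant $c>0$, and there are smooth subvarieties $X$ of $A$ of general type, of dimension $n$ and of arbitrarily large volume, whose torsion points cannot be covered by fewer than $c\vol(X)$ cosets contained in $X$.
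\end{prop}

\begin{proof}
Let $X_1$ be a smooth complete intersection of $g-n$ very ample divisors passing through the origin, and let $X_m$ be its inverse image under multiplication by $m$. Then $X_m$ is a smooth complete intersection of ample divisors, so it is connected and has ample canonical bundle. It is \'etale of degree $m^{2g}$ over $X_1$, so $\vol(X_m)=m^{2g}\vol(X_1)$. It contains the $m^{2g}$ points of order dividing $m$. As $A$ is simple, the only cosets in $X_m$ are points.
\end{proof}

\subsection{Sums and differences of points on a curve}\label{sub:jac}
Let $C$ be a smooth projective curve of genus $\gamma\geq2$, embedded in its jacobian $A$ by means of a base point. Let $m_1,\dots,m_n$ be integers and put
\begin{equation*}
Y=\{m_1P_1+\cdots+m_nP_n\mid P_1,\dots,P_n\in C\}.
\end{equation*}
When all the $m_i$ equal $1$ this is $W_n$, and when $(m_1,m_2)=(1,-1)$ it is the difference surface $C-C$. The canonical bundle of $C^n$ is ample and globally generated, of volume $n!\,(2\gamma-2)^n$. Corollary~\ref{cor:canonical} therefore gives the following bound, which does not depend on the $m_i$.

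\begin{cor}\label{cor:jac}
The set $Y\cap\Gamma$ is covered by at most $2^{6N^2}n!\,(2\gamma-2)^n$ cosets contained in $Y$. If the Kodaira--Spencer map of $A$ is bijective, then $N\leq3n+r$, and this bound is $O_{n,r}(\gamma^n)$.
\end{cor}

The exponent $n$ is attained. Let $C$ be the generic hyperelliptic curve of genus $\gamma>n$, embedded using a Weierstrass point. Its jacobian is simple. In the basis $x^i\,\dd x/y$ of holomorphic differentials, the Kodaira--Spencer forms of its hyperelliptic first order deformations are all the Hankel matrices of size $\gamma$. Each such deformation is induced by a derivation of $K$, so we can choose $\partial$ for which the Kodaira--Spencer map is bijective. Then $A$ is without constant part and $\ell\leq2$. The sums of $n$ distinct Weierstrass points other than the base point give $\binom{2\gamma+1}{n}$ points of order two on $W_n$, and $W_n$ contains no coset of positive dimension.

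\end{document}
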